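# The Altshuler–Shklovskii formulas for random band matrices on all mesoscopic scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Knowles proved the Altshuler–Shklovskii formulas for $d$-dimensional random band matrices of band width $W$ on spectral scales $\eta\gg W^{-d/3}$. For $N\times N$ matrices with $N\le W^C$, we prove them for $\eta\gg N^{-1}$ when $d\ge2$, and for $\eta\gg N^{-1}+W^{-2}$ when $d=1$. The result covers both symmetry classes and non-Gaussian entries. It includes Gaussian fluctuations and the crossover at the Thouless energy. The proof also gives the local semicircle law on the same scales.

## 1. Introduction

### 1.1 The model

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, $N=L^d$ and $M=W^d$, where $W$ is large and $3W\le L\le W^{C_0}$. Let $S$ be a symmetric, translation-invariant stochastic matrix on $\mathbb T$ with
$$\frac{c_0}M\mathbf 1(0<|x-y|\le c_0W)\le S_{xy}\le\frac{C_0}M\mathbf 1(0<|x-y|\le W).\tag{1.1}$$
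The matrix $H=H^*$ has entries $H_{xy}=\sqrt{S_{xy}}A_{xy}$. Up to the symmetry, the $A_{xy}$ are independent copies of a variable $A$ with $\mathbb E|A|^2=1$ and all moments finite. Either $A$ is real with a symmetric law ($\beta=1$), or it is complex with a rotation-invariant law ($\beta=2$). Put $\kappa_4=\mathbb E|A|^4-1-2/\beta$.

Fix real functions $\phi_1,\dots,\phi_r$, either all Schwartz or all equal to the Cauchy kernel. For $|E_i|\le2-\kappa$ set
$$f_i(x)=\eta^{-1}\phi_i\big((x-E_i)/\eta\big),\qquad X_i=\operatorname{Tr}f_i(H),\qquad\omega=|E_1-E_2|.$$

### 1.2 Previous results

Altshuler and Shklovskii [AS] predicted that, above the Thouless energy $\eta_c=W^2/L^2$, the covariance of $X_1$ and $X_2$ follows the power law $(\omega+\eta)^{d/2-2}$.

Erdős and Knowles [EK1, EK2] proved this for $\eta=M^{-\rho}$ with $\rho<1/3$, when $|A|=1$ and $S$ is uniform on a ball. For general entries they require $\rho<1/7$. Their normalization differs from ours by a scalar factor, which can be absorbed into $E_i$ and $\eta$. To our knowledge these ranges have not been improved. Fluctuations are understood on the global scale for band matrices [Sh], and on all mesoscopic scales for mean-field matrices [HK, EL].

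Local laws on optimal scales were obtained recently. In $d=1$ they are due to Yau and Yin [YY], and to Erdős and Riabov [ER] for general entries. In $d\ge2$ they were proved for complex Gaussian block models [DYYY1, DYYY2]; see also [LY]. We do not use these results.

### 1.3 New results

Define the nonincreasing functions
$$g(s)=\frac1{Ns}+\frac{s^{-(1-d/2)_+}}M,\qquad\mathcal R(s)=\frac1{s^2}+\frac NM\,s^{-(2-d/2)_+}.$$
Here $\mathcal R$ is the natural size of the covariance, up to a logarithm when $d=4$, and $g$ will be the relative error. With $a_\ell(f)=\frac1\pi\int_0^\pi f(2\cos\theta)\cos\ell\theta\,d\theta$, the main term is
$$\mathcal V(f,h)=\frac2\beta\sum_{\ell\ge1}\ell\,a_\ell(f)a_\ell(h)\operatorname{Tr}S^\ell+2\kappa_4\,a_2(f)a_2(h)\operatorname{Tr}S^2.$$

**Theorem 1.** Fix $\delta,\varepsilon\in(0,1)$. Suppose $\eta\le M^{-\delta}$ and $g(\eta)\le M^{-\delta}$. Then, with $s=\omega+\eta$,
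$$\operatorname{Cov}(X_1,X_2)=\mathcal V(f_1,f_2)+O\big(W^\varepsilon g(s)\mathcal R(s)\big).\tag{1.2}$$
For $r\ge3$ the joint cumulant of $X_1,\dots,X_r$ is $O(W^\varepsilon g(\eta)\mathcal R(\eta)^{r/2})$, so the fluctuations are asymptotically Gaussian. Moreover, $\mathbb EX_i=N\int f_i\,d\rho_{\rm sc}+O(W^\varepsilon N/M)$, where $\rho_{\rm sc}$ is the semicircle law on $[-2,2]$.

The hypothesis on $g$ means $\eta\gg N^{-1}$ for $d\ge2$, and $\eta\gg N^{-1}+W^{-2}$ for $d=1$.

- The threshold $N^{-1}$ cannot be lowered. Below it, for compactly supported $\phi_i$ and most $E_i$, we have $X_i=0$ with probability tending to one.
- At $\eta=W^{-2}$ in $d=1$, the predicted variance reaches the Poisson value $N/\eta$, and localization is expected to take over (compare [Dr, FZ]). We do not prove that the formula fails below this scale.
- The error term is also new in the old range. The unspecified exponent $c_0$ in [EK2, Theorem 2.2] may be any number below $1/2$, if $\mathcal V$ is used as the main term.

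To make the power laws explicit, let $\hat f(t)=\int f(x)e^{itx}dx$ and
$$v=\sqrt{4-E_1^2},\qquad\mathsf D=\frac1{2W^2}\sum_xS_{0x}\,xx^{\mathsf T},\qquad\mathsf n=\frac{(L/W)^d}{\sqrt{\det\mathsf D}},\qquad\Pi(t)=\sum_{q\in\frac{2\pi W}L\mathbb Z^d}e^{-vt\,q\cdot\mathsf Dq}.$$

**Corollary 2.** Assume in addition that the $\phi_i$ are Schwartz and $s\le M^{-\delta}$.

(i) *Thouless crossover.* For $d\le3$ there is $c>0$ such that
$$\operatorname{Cov}(X_1,X_2)=\frac1{2\beta\pi^2}\int|t|\,\Pi(|t|)\hat f_1(t)\hat f_2(-t)\,dt+O(W^{-c}\mathcal R(s)).$$

(ii) *First formula.* If $d\le3$, $\omega=0$ and $\eta\ge W^\delta\eta_c$, then
$$\operatorname{Cov}(X_1,X_2)=\frac{\mathsf n\,\eta^{d/2-2}}{2\beta\pi^2(4\pi v)^{d/2}}\Big(\int|t|^{1-d/2}\hat\phi_1(t)\hat\phi_2(-t)\,dt+o(1)\Big).$$

(iii) *Second formula.* If $\int\phi_i=1$ and $\omega\ge W^\delta(\eta+\eta_c)$, then
$$\operatorname{Cov}(X_1,X_2)=\frac{\mathsf n}{\beta\pi^2v^2(4\pi)^{d/2}}\times\begin{cases}-\Gamma(2-\frac d2)\cos\frac{\pi d}4\,(\omega/v)^{d/2-2}(1+o(1)),&d=1,3,\\(\mathsf q-1)|\log\omega|+O\big(1+W^\varepsilon/(M\omega)\big),&d=2,\\|\log s|\,(1+o(1)),&d=4.\end{cases}$$
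Here $\mathsf q=\frac1{32}\sum_xS_{0x}|\mathsf D^{-1/2}x/W|^4$. For $d=4$ the condition on $\omega$ can be weakened to $s\ge W^\delta\eta_c$.

Thus the two-dimensional logarithm found in [EK1] persists for all $\omega\gg W^{-2}$. Up to $W^\varepsilon$, our error there has the size of the weak localization correction predicted in [KL].

Let $G(z)=(H-z)^{-1}$, and let $m=m(z)$ solve $m+m^{-1}=-z$ with $|m|<1$.

**Theorem 3.** Suppose $|\operatorname{Re}z|\le2-\kappa$, $\eta=\operatorname{Im}z\in(0,1]$ and $g(\eta)\le M^{-\delta}$. For all $\varepsilon,D>0$, with probability $1-O(W^{-D})$,
$$\max_{x,y}|G_{xy}-m\delta_{xy}|\le W^\varepsilon g(\eta)^{1/2}.$$
With the same probability, every normalized eigenvector with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies $\|u\|_\infty^2\le W^\varepsilon(N^{-1}+\mathbf 1_{d=1}W^{-2})$.

For $d\ge2$ and real or non-Gaussian entries, this also appears to be new. We do not treat the long-range profiles or the interpolation between symmetry classes considered in [EK2].

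### 1.4 Method

We put $n$ orbitals on each site, as in Wegner's model [We], and set $n=1$ only at the end. The proof has three parts.

1. Each coefficient of the formal $1/n$ expansion gains a factor $g$ per order (Section 3).
2. Suppose expectations are very close, for all $n\ge1$, to *some* polynomials in $1/n$ of bounded degree. Then they are close to the formal expansion, even at $n=1$. This gives a local law (Section 4).
3. A local law on one scale lets us carry approximate polynomiality to a slightly smaller scale (Section 5). This step needs no cancellations, since the polynomials are never computed.

Several ideas are borrowed. The flow equation is of Polchinski type [Po, KKS]. Its algebra is that of the loop hierarchy in [YY], where Ward identities also control the zero mode. Interpolation in $1/n$ is inspired by [CGTV]. Combining characteristics [vSW] with a comparison step follows the zigzag strategy of [ER]. Expanding Gaussian expectations with correlated copies and bounding crossings in operator norm is in the spirit of [BBvH, Pa].

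## 2. Notation and standard tools

Let $\mathbb T_n=\mathbb T\times\{1,\dots,n\}$ and $\mathsf M=nM$. The *lift* of a kernel $a$ on $\mathbb T$ is the matrix on $\mathbb T_n$ with entries $a_{xy}/n$. Lifting respects matrix products. We write $S$ also for its lift, and let $H$ be the corresponding random matrix on $\mathbb T_n$.

Constants never depend on $W,L,n,\eta$, and they depend on the law of $A$ only through bounds on its moments. We write $X\lesssim Y$ for $X\le C(\log\mathsf M)^CY$; in Section 3 the logarithm is $\log M$. An event is *overwhelming* if it fails with probability $O(\mathsf M^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le\mathsf M^\varepsilon Y$ is overwhelming for every $\varepsilon>0$. Bounded values of $\mathsf M$ are absorbed into constants.

An *$\eta$-family* is a bounded collection of parameters $z_\sigma$ such that $|\operatorname{Re}z_\sigma|\le2-\kappa$ for some fixed $\kappa>0$, $|\operatorname{Im}z_\sigma|\asymp\eta$, and $|\operatorname{Im}z_\sigma|<2$. For such parameters $|m|\asymp|\operatorname{Im}m|\asymp1$ and $1-|m|\asymp\eta$. For two of them put $\xi=mm'$.

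- If they lie in the same half-plane, then $|1-\xi|\asymp1$.
- If they lie in opposite half-planes, then $|m-m'|\asymp1$ and $|1-\xi|\asymp|z-z'|$.

Momenta lie in the group $\frac{2\pi W}L\mathbb Z^d/2\pi W\mathbb Z^d$, with the periodic norm. The function $\hat S(q)=\sum_{|x|\le W}S_{0x}e^{iq\cdot x/W}$ is defined for all real $q$ and is even. By (1.1),
$$1-|\hat S(q)|\ge c\min(1,|q|^2).\tag{2.1}$$
Each derivative of $\hat S$ is bounded in $L^\infty$ and, by Parseval, in $L^2([-\pi W,\pi W]^d)$.

We use two external results.

**(T1)** [Tr] Let $Y_e$ be independent centred matrices of dimension at most $\mathsf M^C$, with $\|Y_e\|\le b$. Put $\varsigma^2=\|\sum\mathbb EY_eY_e^*\|+\|\sum\mathbb EY_e^*Y_e\|$. Then
$$\mathbb P\Big(\Big\|\sum Y_e\Big\|\ge u\Big)\le C\mathsf M^Ce^{-cu^2/(\varsigma^2+bu)}.$$
For Gaussian multiples of fixed matrices, this holds with $b=0$.

**(T2)** Fix $W$, $L$ and a nonreal $z$, and let $n\to\infty$. Then $\|H\|\le C$ is overwhelming (by truncation and [BvH]), and $G_{xy}-m\delta_{xy}\prec n^{-1/2}$ [EKYY].

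## 3. The formal expansion

### 3.1 Graphs and diagrams

A *graph* has vertices labelled by $\mathbb T_n$ and two kinds of edges.

- A *resolvent edge* from $x$ to $y$ carries $G(z_\sigma)_{xy}$. Its direction is immaterial if $\beta=1$.
- A *kernel edge* carries the lift of a translation-invariant kernel $a$ with $\sum_y|a_{xy}|\le C$ and $|a_{xy}|\le C/M$.

A *leg* is a vertex that meets one incoming resolvent edge, one outgoing resolvent edge, and nothing else. The other vertices are grouped into *molecules*, the classes connected by kernel edges. A component consisting only of legs is a *ring*. We write $k$ for the number of legs and $l$ for the number of molecules.

The value of a component is the product over its edges, summed over all labels except the torus coordinates of its legs. Let $K(x_1,\dots,x_k)$ be $n^{-1}$ times the joint cumulant of the values of the components. For $\sum p_i=0$ put
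$$\hat K(p)=N^{-1}\sum_{\mathbf x}K(\mathbf x)\,e^{i\sum p_i\cdot x_i/W}.$$

We also need a formal deformation. Let $\mathsf S$ be any real, symmetric, translation-invariant kernel on $\mathbb T$, with row sum $\mathsf t$. Define expectations of polynomials in $H$ by the moment–cumulant formula. Keep the cumulants of order at least four, and take as second cumulants
$$n^{-1}\mathsf S_{xy}(\delta_{xv}\delta_{yu}+\mathbf 1_{\beta=1}\delta_{xu}\delta_{yv})\qquad\text{for the pair }H_{xy},H_{uv}.$$
Regard
$$G=(H+m^{-1}+\mathsf tm)^{-1}=m\sum_{a\ge0}\big(-m(H+\mathsf tm)\big)^a\tag{3.1}$$
as a formal power series in $m$. The original model is $\mathsf S=S$.

Each coefficient of $K$ is a finite sum of *diagrams*. A diagram partitions the factors $H$ into blocks of even size and identifies indices as the cumulants require. A pair becomes an edge of weight $\mathsf S_{xy}/n$. A block of size $2i\ge4$ becomes an edge of weight $\mathrm{const}\cdot(S_{xy}/n)^i$.

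Exactly the connected diagrams contribute to a cumulant. Summing over orbitals gives the power $n^{-j}$, where
$$j=\text{cycle rank of the diagram}+\sum_{\text{blocks}}(i-1).$$
This defines $K=\sum_{j\ge0}n^{-j}K^{(j)}$.

Diagrams of order zero are trees whose blocks are pairs. A closed walk on a tree uses each edge an even number of times. Hence $K^{(0)}=0$ for a union of two or more rings. For a single ring with one leg or two legs, respectively,
$$K^{(0)}=m,\qquad K^{(0)}=\Theta:=\xi(1-\xi\mathsf S)^{-1}.\tag{3.2}$$
The first value solves the tree recursion $K^{(0)}=(m^{-1}+\mathsf tm-\mathsf tK^{(0)})^{-1}$. For the second, a path of $a$ edges between the legs contributes $\xi^{a+1}\mathsf S^a$.

### 3.2 The flow equation

Let $\mathsf S$ vary along a path. Differentiating a diagram either differentiates $\mathsf t$ or marks a pair. Removing a marked pair cuts the resolvent edges in two places and rejoins the four ends at two new legs $x,y$. The remaining diagram has one or two components. So the marked pairs give a bounded number of *loop terms* and *tree terms*,
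$$\sum_{x,y}\dot{\mathsf S}_{xy}K_0^{(j-1)}(\mathbf x,x,y),\qquad\sum_{x,y}\dot{\mathsf S}_{xy}K_1^{(j_1)}(\mathbf x_I,x)K_2^{(j_2)}(y,\mathbf x_{I^c}).\tag{3.3}$$
In a loop term the number of molecules is unchanged. In a tree term $j_1+j_2=j$, $l_1+l_2=l$ and $k_1+k_2=k+2$.

Order the triples $(j,l,k)$ lexicographically. A factor of a tree term can fail to precede $(j,l,k)$ only if the other factor is one of the two in (3.2).

- The factors $m$ replace one $G$ by $\dot{\mathsf t}mG^2$. They cancel against $\dot{\mathsf t}\,\partial_{\mathsf t}G=-\dot{\mathsf t}mG^2$.
- A factor $\Theta$ arises once for each leg $i$, by cutting on both sides of that leg. Write $\Theta_i$ and $\xi_i$ for its values there.

Therefore, apart from the two explicit cases (3.2),
$$\dot K^{(j)}=\sum_{i=1}^k(\Theta_i\dot{\mathsf S})_iK^{(j)}+\mathcal E.\tag{3.4}$$
The $i$-th operator acts on $x_i$, and $\mathcal E$ is a sum of terms (3.3) involving only earlier triples.

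At $\mathsf S=0$ there are finitely many diagrams of each order. Solving (3.4) recursively shows that $K^{(j)}$ is holomorphic in $\{|m_\sigma|<1\}$ whenever $\|\mathsf S\|\le1$.

### 3.3 Bounds on the coefficients

Fix $\lambda_0\le1/4$ such that $\hat S(q)\ge1/2$ for $|q|^2\le\lambda_0$. For an $\eta$-family with $g(\eta)\le1$, put
$$s=\frac{\lambda_0}4\min_{\sigma,\sigma'}|1-m_\sigma m_{\sigma'}|,\qquad\text{so that }c\eta\le s\le\lambda_0/2.$$

**Proposition 4.** Let $\mathsf S=S$. For every graph,
$$|\hat K^{(j)}(0)|\lesssim s^{1-k-l}g(s)^j.\tag{3.5}$$
For a union of $r\ge2$ rings with one leg each, and $j\ge1$,
$$N|\hat K^{(j)}(0)|\lesssim s^{2-r}\mathcal R(s)\,g(s)^{j-1}.\tag{3.6}$$

*Proof.* Let $\chi$ be a smooth even function with $0\le\chi\le1$, equal to $1$ on $|q|\le1/4$ and supported in $|q|\le1/2$. Define
$$\hat{\mathsf S}_\lambda(q)=\hat S(q)-(\lambda-s)\chi(q/\sqrt\lambda),\qquad s\le\lambda\le\lambda_0.$$
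We move linearly from $0$ to $\mathsf S_{\lambda_0}$, and then lower $\lambda$ until we reach $\mathsf S_s=S$. Write $g=g(s)$.

*Step 1: the path $t\mathsf S_{\lambda_0}$, $0\le t\le1$.* By (2.1), $|\hat{\mathsf S}_{\lambda_0}|\le1-c$. So every derivative of $\hat\Theta-\xi$ is bounded in $L^2$. Parseval, Cauchy–Schwarz and periodization give
$$\sum_x(1+|x|/W)^2|\Theta_{0x}|\le C.$$
The same bound holds for $\mathsf S_{\lambda_0}$, whose entries are also $O(1/M)$.

Use the norm $N^{-1}\sum_{\mathbf x}w(\mathbf x)|K(\mathbf x)|$, where $w=(1+\operatorname{diam}\mathbf x/W)^2$ if $l=0$ and $w=1$ otherwise. At $t=0$, summing along a spanning tree bounds each diagram of order $j$ by $CM^{-j}$.

Along the path, the linear operator in (3.4) is bounded. Tree terms are bounded by products of norms, and loop terms gain a factor $C/M$. By induction and Grönwall's inequality,
$$\|K^{(j)}\|\le CM^{-j}\quad\text{at }\mathsf S=\mathsf S_{\lambda_0}.\tag{3.7}$$

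*Step 2: norms for the second path.* Let $\Omega_\lambda=\{p:\sum p_i=0,\ |p_i|\le\sqrt\lambda\}$ and $\Delta_hF(p)=F(p+h)-F(p)$. Define
$$[F]_0=\sup|F|,\qquad[F]_1=\sup\frac{|\Delta_hF|}{|h|},\qquad[F]_2=\sup\frac{|\Delta_h\Delta_{h'}F|}{|h||h'|},$$
where all arguments of $F$ lie in $\Omega_\lambda$. Put $\|F\|_\lambda=[F]_0+\sqrt\lambda[F]_1+\lambda[F]_2$ if $l=0$, and $\|F\|_\lambda=[F]_0$ if $l\ge1$. These norms are submultiplicative up to a constant.

If $F$ is even, then
$$2(F(p)-F(0))=\Delta_p\Delta_pF(-p),\qquad2\Delta_hF(p)=\Delta_{2p+h}\Delta_hF(-p-h).$$
Hence, for even $F$,
$$\|F\|_\lambda\le C\big(|F(0)|+\lambda[F]_2\big).\tag{3.8}$$

For $|\xi|\le1$ and $0\le y\le1$ we have $|1-\xi y|\asymp|1-\xi|+1-y$. On $|q|\le\sqrt\lambda$ we have $c(\lambda-s)\le1-\hat{\mathsf S}_\lambda\le C\lambda$, and the first two derivatives of $\hat{\mathsf S}_\lambda$ are $O(\sqrt\lambda)$ and $O(1)$. Since $|1-\xi_i|\ge s$, it follows that
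$$\|\hat\Theta_i^{\pm1}\|_\lambda\le C(\lambda+|1-\xi_i|)^{\mp1}.\tag{3.9}$$

*Step 3: proof of (3.5).* We prove by induction on $(j,l,k)$ that
$$\|\hat K^{(j)}_\lambda\|_\lambda\lesssim\lambda^{1-k-l}g^j\qquad(s\le\lambda\le\lambda_0).\tag{3.10}$$
The cases (3.2) follow from $|m|\le1$ and (3.9).

The multiplier $\partial_\nu\hat{\mathsf S}_\nu$ is bounded, smooth on the scale $\sqrt\nu$, and supported in $|q|\le\sqrt\nu/2$. Its support contains at most $CN\gamma_\nu$ momenta, where
$$\gamma_\nu=N^{-1}+M^{-1}\nu^{d/2}\le\nu g.$$
In Fourier space a loop term is $N^{-1}\sum_q\partial_\nu\hat{\mathsf S}_\nu(q)\hat K_0^{(j-1)}(p,q,-q)$. Its norm is therefore
$$\lesssim\gamma_\nu\,\nu^{-1-k-l}g^{j-1}.\tag{3.11}$$

A tree term is $\partial_\nu\hat{\mathsf S}_\nu(q)\hat K_1\hat K_2$, with $q$ fixed by momentum conservation. For increments below $c\sqrt\nu$, either the multiplier vanishes at all the points involved, or $|q|\le\sqrt\nu$ at all of them. Larger increments are controlled by differences of lower order. So the induction hypothesis applies to both factors, and altogether
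$$\|\hat{\mathcal E}_\nu\|_\nu\lesssim\nu^{-k-l}g^j.$$

Put
$$\Gamma_\lambda=\hat K_\lambda^{(j)}\Big/\prod_i\hat\Theta_i(p_i),\qquad b_\lambda=\prod_i\big(1+|1-\xi_i|/\lambda\big).$$
Since $\partial\hat\Theta=\hat\Theta^2\partial\hat{\mathsf S}$, this division removes the linear term in (3.4). Thus
$$\|\partial_\nu\Gamma_\nu\|_\nu\lesssim b_\nu\nu^{-l}g^j.$$
By (3.7), $\|\Gamma_{\lambda_0}\|_{\lambda_0}\le Cg^j$. For $\nu\ge\lambda$ we have $1\le b_\nu\le b_\lambda$ and $\Omega_\lambda\subset\Omega_\nu$. By (3.9) it suffices to show $\|\Gamma_\lambda\|_\lambda\lesssim b_\lambda\lambda^{1-l}g^j$.

If $l\ge1$, this follows by integrating in $\nu$.

If $l=0$, integration gives $[\Gamma_\lambda]_2\lesssim b_\lambda g^j$. The function $\Gamma_\lambda$ is even by reflection symmetry. By (3.8) it remains to bound $\Gamma_\lambda(0)$, and there are two cases.

- Suppose that at every leg the two spectral parameters lie in the same half-plane. Then $b_\nu\asymp\nu^{-k}$, so $\int_\lambda^{\lambda_0}b_\nu\,d\nu\lesssim\lambda b_\lambda$ and $\lambda b_\lambda\ge c$. This is enough.
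- Otherwise, choose a leg whose parameters lie in opposite half-planes. At zero momentum this leg is summed freely. The resolvent identity for (3.1) reads
$$GG'=\frac{\xi\,(G-G')}{(m-m')(1-\mathsf t\xi)}.$$
It holds for every $n$, hence in every order. The scalar factor is $O(1/\lambda)$, and the two resulting graphs have $k-1$ legs. By induction $|\hat K^{(j)}_\lambda(0)|\lesssim\lambda^{1-k}g^j$, that is, $|\Gamma_\lambda(0)|\lesssim\lambda b_\lambda g^j$.

This proves (3.10). Setting $\lambda=s$ gives (3.5).

*Step 4: proof of (3.6).* Consider, at $p=0$, unions of rings in which each ring carries only one spectral parameter. A tree term splits one such ring into two, so it stays in this class. The linear coefficient in (3.4) is now $O(1)$.

Put $I_k(\lambda)=M^{-1}+\gamma_\lambda\lambda^{-k}$. We claim that in this class
$$|\hat K_\lambda^{(0)}(0)|\le C,\qquad|\hat K_\lambda^{(j)}(0)|\lesssim g^{j-1}I_k(\lambda)\quad(j\ge1).$$
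The first bound follows at once by induction on $k$.

For the second, note that $I_k(\nu)\le CI_k(\lambda)$ for $\nu\ge\lambda$. By (3.7) it suffices to bound each term of $\hat{\mathcal E}_\nu(0)$ by $g^{j-1}I_k(\nu)/\nu$.

- For loop terms this is (3.11).
- In a tree term with $j_1=0$ we have $k_1\ge2$, so $k_2\le k$ and $I_{k_2}\le I_k$.
- If $j_1,j_2\ge1$, log-convexity in $k$ gives $I_{k_1}I_{k_2}\le I_1I_{k+1}\le CgI_k/\nu$.

Finally, $NI_r(s)\le Cs^{2-r}\mathcal R(s)$. ∎

### 3.4 The leading order

Let
$$\mathcal F(\xi)=-\frac2\beta\operatorname{Tr}\log(1-\xi S)+\frac{\kappa_4}2\xi^2\operatorname{Tr}S^2,\qquad\mathcal C(z_1,z_2)=\partial_{z_1}\partial_{z_2}\mathcal F(m_1m_2).$$

**Lemma 5.** Let $\mathsf S=S$ and consider $r\ge2$ rings with one leg each. Then $N\hat K^{(1)}(0)=\mathcal C(z_1,z_2)$ if $r=2$, and $\hat K^{(1)}(0)=0$ if $r\ge3$.

*Proof.* Up to a deterministic term, $\operatorname{Tr}G=-\partial_z\operatorname{Tr}\log(1+m(H+m))$. Expand these logarithms in words in the letters $H$ and $m$. A letter $m$ has weight $-m^2$, and two consecutive letters $H$ paired with each other have weight $m^2$. These cancel. Only diagrams with no letter $m$ and no pendant pair edge remain.

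In order one, such a diagram is either a cycle of pair edges or a single block of size four. On a cycle the walks cannot turn back, because a turning point would be a pendant vertex. Both kinds of diagram therefore carry at most two closed walks.

For $r=2$, a cycle of length $\ell$ has $\ell$ relative rotations and $2/\beta$ relative orientations. It contributes $\frac2\beta\,\ell\cdot\ell^{-2}\xi^\ell\operatorname{Tr}S^\ell$. The block of size four contributes $\frac{\xi^2}4\cdot2\kappa_4\operatorname{Tr}S^2$. The sum is $\mathcal F(\xi)$. ∎

## 4. Consequences of approximate polynomiality

A *polynomial array* in some matrices is an array indexed by a power of $\mathbb T_n$, built from the following ingredients:

- entries of those matrices and Kronecker deltas;
- the scalar $1/n$;
- functions of the torus coordinates that are bounded by $W^C$.

We allow a bounded number of products, sums, and summations of an index over $\mathbb T_n$. The recipe, including the coefficient functions, must not depend on $n$. A scalar polynomial array is called an *observable*.

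**Property $\mathbf P(\eta)$.** For every entry law as in §1.1, every observable $O$ in the resolvents of an $\eta$-family, and every $D$, there is a Laurent polynomial $P_D$ with
$$\mathbb EO=P_D(1/n)+O(\mathsf M^{-D})\qquad\text{for all }n\ge1.$$
The exponents occurring in $P_D$ are bounded independently of $W,L,\eta$.

**Lemma 6.** Assume $\mathbf P(\eta)$. For every graph and every $D$ there is a constant $J$ such that the true cumulant satisfies
$$K=\sum_{j=0}^Jn^{-j}K^{(j)}+O(\mathsf M^{-D})\qquad\text{for all }n\ge1.$$

*Proof.* Cumulants are polynomials in expectations, so $K$ has approximants $P_D$ as above. For fixed $W,L,z_\sigma$ it therefore has an asymptotic expansion $\sum_jF_jn^{-j}$ as $n\to\infty$. The coefficients of $P_D$ with $j<D$ are the $F_j$.

Let $J$ be the degree bound for $P_D$, and take $D'>\max(D,J)$. The difference $P_{D'}-P_D$ has bounded degree and is $O(M^{-D})$ at $1,\frac12,\frac13,\dots$. By interpolation all its coefficients are $O(M^{-D})$. So for $D\le j\le J$ the coefficients of $P_D$ equal $F_j+O(M^{-D})$. This proves the lemma with $F_j$ in place of $K^{(j)}$.

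It remains to identify $F_j$. Fix $W,L,z_\sigma$ and replace every $m_\sigma$ by $\rho m_\sigma$, so that
$$G=\rho m(1+\rho mH+\rho^2m^2)^{-1}.$$
Condition on the event $\|H\|\le C$ from (T2), and call the resulting cumulant $F(n,\rho)$. It is holomorphic and $O(n^C)$ on a fixed complex neighbourhood $U$ of $[0,1]$.

Up to errors smaller than every power of $n$, the Taylor coefficients of $F(n,\cdot)$ at $0$ are the formal ones. On a short interval $I$ ending at $1$, property $\mathbf P(\eta)$ gives a uniform expansion $F(n,\rho)\sim\sum_jF_j(\rho)n^{-j}$.

Fix $j$ and a large $J'$. Choose finitely many numbers $u_i$ with $\sum_iu_ii^{-j'}=\delta_{jj'}$ for $-C\le j'<J'$, and put
$$h_n(\rho)=n^j\sum_iu_iF(in,\rho).$$
Then $h_{2n}-h_n$ is $O(n^{j-J'})$ on $I$ and $O(n^{j+C})$ on $U$. By the two-constants theorem it is $O(n^{j+C-\theta J'})$ on a smaller neighbourhood of $[0,1]$, where $\theta>0$ does not depend on $J'$.

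For large $J'$, the sequence $h_{2^a}$ thus converges there to a holomorphic function equal to $F_j$ on $I$. The Taylor coefficients of the limit at $0$ are the $n^{-j}$ coefficients of the formal ones. Hence $F_j=K^{(j)}$ for $j\ge0$, and $F_j=0$ for $j<0$. ∎

**Lemma 7.** Assume $\mathbf P(\eta)$ and $g(\eta)\le1$. For two members of an $\eta$-family let $T_{xy}=G_{xy}G'_{yx}$ and $\Theta=\xi(1-\xi S)^{-1}$. Then
$$\max_{x,y}|G_{xy}-m\delta_{xy}|+\eta\|S(T-\Theta)S\|\prec(g(\eta)/n)^{1/2}.\tag{4.1}$$

*Proof.* Put $Z=\eta S(T-\Theta)S$, and consider
$$O_1=\frac1{nN}\sum_{x,y}|G_{xy}-m\delta_{xy}|^{2p},\qquad O_2=\operatorname{Tr}(Z^*Z)^p.$$
Multiplying out $O_1$ gives graphs with one molecule, formed by the kernel $1/N$. A term of $O_2$ with $l\ge1$ factors $T$ or $T^*$ is $\eta^l$ times a graph with $l$ molecules. Its kernels are products of $S^2$ with factors $\eta\Theta S^2$ or their adjoints. The term with no factor $T$ is a single vertex with such a kernel.

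Lemma 6 and (3.5) give, for both observables,
$$\mathbb EO=nN\sum_{j\le J}c_jn^{-j}+O(\mathsf M^{-D}),\qquad|c_j|\lesssim g(\eta)^j.$$

We claim that $c_j=0$ for $j<p$. To see this, fix everything except $n$. By (T2), $\mathbb EO_1\le n^{1-p+o(1)}$.

For $O_2$, note that $n(STS)_{xy}$ is an average of the numbers $n^{-1}\operatorname{Tr}(\mathsf P_aG\mathsf P_bG')$, where $\mathsf P_a$ projects onto the site $a$. By Lemma 6 and (3.2), such a number has mean $\Theta_{ab}+O(1/n)$, with $\Theta$ here the kernel on $\mathbb T$. Changing one row and column of $H$ is a perturbation of rank two, and changes the number by $O(1/n)$. By Azuma's inequality, $nZ_{xy}=O(n^{-1/2})$ in every $L^p$. Since $Z$ has rank at most $N$, we get $\mathbb EO_2=O(n^{-p})$. The claim follows.

Hence $\mathbb EO\lesssim nN(g(\eta)/n)^p$ for every $p$. Markov's inequality gives (4.1). ∎

## 5. Proof of approximate polynomiality

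**Proposition 8.** Property $\mathbf P(\eta)$ holds uniformly for $\eta\le1$ with $g(\eta)\le M^{-\delta}$.

Put $\alpha=\delta/1000$. If $\eta\ge M^{-2\alpha}$, set $\tau=1$. Otherwise set $\tau=\eta M^\alpha$, and assume that $\mathbf P$, and hence (4.1), holds on all scales in $[\tau,1]$. In both cases $\tau/\eta\le M^{2\alpha}$.

We deduce $\mathbf P(\eta)$. Since $\eta\ge1/N$, a bounded number of such steps proves the proposition.

### 5.1 Weighted norms

For a Hermitian matrix $H_0$, and with $E_\sigma=\operatorname{Re}z_\sigma$, define $Q_\zeta>0$ by
$$Q_\zeta^2=1+\sum_\sigma\ \sum_{a\ge0:\,2^a\zeta<1}\operatorname{Im}(H_0-E_\sigma-i2^a\zeta)^{-1}\asymp1+\sum_\sigma(|H_0-E_\sigma|+\zeta)^{-1}.$$
Put $Q=Q_\tau$, so that $1\le Q^2\le C/\tau$.

If $\tau<1$, we will take $H_0$ to be a band matrix from our class, possibly multiplied by $\sqrt{1-\tau}$. By (4.1) the following event is then overwhelming:
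$$(Q^2)_{xx}\le C\log\mathsf M,\qquad|(Q^2)_{xy}|\le\mathsf M^{-\delta/3}\quad(x\ne y).\tag{5.1}$$
If $\tau=1$, then $Q=1$ and (5.1) is trivial.

Define
$$\|B\|_*=\|QBQ\|,\qquad\|Z\|_\circ=\|Q^{-1}ZQ^{-1}\|.$$
Then $\|ZBZ'\|_\circ\le\|Z\|_\circ\|B\|_*\|Z'\|_\circ$. Let $e_{xy}$ be the matrix units. On (5.1) we have $\|e_{xy}\|_*\lesssim1$ and $|Z_{xy}|\lesssim\|Z\|_\circ$.

**Lemma 9.** Assume (5.1). Let $\Psi$ be a multilinear map into a normed space, with $\|\Psi(B_1,B_2,\dots)\|\le\prod_a\|B_a\|_*$. Then
$$\Big\|\sum_{x,y}S_{xy}\Psi(e_{xx},e_{yy})\Big\|\lesssim\tau^{-1}\mathsf M^{-\delta/6},\tag{5.2}$$
$$\Big\|\sum_{x,y}(S_{xy})^i\,\Psi(e^1_{xy},\dots,e^{2i}_{xy})\Big\|\lesssim\tau^{-1}\mathsf M^{1-i}.\tag{5.3}$$
In (5.3), each $e^a_{xy}$ is $e_{xy}$ or $e_{yx}$, according to a fixed pattern.

*Proof.* Let $u$ be a standard real Gaussian vector. The sum in (5.2) equals $\mathbb E\Psi(\operatorname{diag}u,\operatorname{diag}Su)$.

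For $Q(\operatorname{diag}u)Q$, the parameter in (T1) is $\varsigma^2\le2\|Q\|^2\max_x(Q^2)_{xx}\lesssim1/\tau$. For $Q(\operatorname{diag}Su)Q$ it is
$$2\|Q(S^2\circ Q^2)Q\|\lesssim\tau^{-1}\mathsf M^{-\delta/3}.$$
Here $\circ$ is the entrywise product, and we used the Schur test together with $(S^2)_{xx}\le C/\mathsf M$. Now (T1) and Cauchy–Schwarz give (5.2).

For (5.3), attach independent random variables to each ordered pair $(x,y)$. These are a Bernoulli variable $\pi_{xy}$ of mean $\tau S_{xy}$, and phases $\varphi^1_{xy},\dots,\varphi^{2i}_{xy}$ that are uniform subject to having product one. Put
$$B_a=\sum_{x,y}\pi_{xy}\varphi^a_{xy}(\mathsf MS_{xy})^{(i-1)/(2i)}e^a_{xy}.$$
A product of one phase for each $a$ has mean zero unless all the phases belong to the same pair. So $\mathbb E\Psi(B_1,\dots,B_{2i})$ is $\tau\mathsf M^{i-1}$ times the sum in (5.3).

For $QB_aQ$, (T1) applies with $b\lesssim1$ and $\varsigma^2\le C\tau\|Q\|^2\max_x(Q^2)_{xx}\lesssim1$. Hölder's inequality finishes the proof. ∎

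### 5.2 Creating a Gaussian component

Let $H^{\rm G}$ be an independent Gaussian matrix with the covariance of $H$. For $1-\tau\le t\le1$ put
$$H^t=\sqrt tH+\sqrt{1-t}H^{\rm G}.$$
These matrices belong to our class, with uniform moment bounds. Build $Q$ from $H_0=H^t$. By functional calculus the resolvents of $H^t$ satisfy $\|G(z_\sigma)\|_\circ\le C\tau/\eta$.

The cumulant expansion gives, for any observable $O$ and large enough $i_0$,
$$\frac d{dt}\mathbb EO(H^t)=\mathbb E(\mathcal D_tO)(H^t)+O(\mathsf M^{-D}),\qquad\mathcal D_t=\sum_{i=2}^{i_0}c_it^{i-1}\sum_{x,y}(S_{xy})^i(\partial_{xy}\partial_{yx})^i.\tag{5.4}$$
The second cumulants cancel, and $c_i$ is a multiple of the cumulant of $A$ of order $2i$.

To bound the remainder in (5.4), note that with overwhelming probability all entries of $H$ are at most $\mathsf M^{-2/5}$, and all entries of $G$ are $\lesssim\mathsf M^{2\alpha}$. The second bound survives a change of size $\mathsf M^{-2/5}$ in one entry, by the resolvent expansion. So each further order gains a factor $\mathsf M^{-1/3}$. Here and below, exceptional events are handled with $\|G\|\le C/\eta$.

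The expression $\mathcal D_tO$ is again an observable, so (5.4) can be iterated, with a new $i_0$ each time. Each monomial of $O$ can be written as $\operatorname{Tr}(G_1B_1\cdots G_kB_k)$ with matrix units $B_a$. Each derivative inserts one matrix unit and one resolvent. By (5.3), each operator $\mathcal D_t$ therefore costs a factor
$$\lesssim\max_{i\ge2}\tau^{-1}\mathsf M^{1-i}(\tau/\eta)^{2i}\le\tau^{-1}\mathsf M^{-1/2}.$$

Each time integral has length at most $\tau$. After $p$ iterations the last term is $\lesssim\mathsf M^{C-p/2}$, where $C$ depends only on $O$. Taking $p$ large, we obtain an observable $\tilde O$ with
$$\mathbb EO(H)=\mathbb E\tilde O(H^{1-\tau})+O(\mathsf M^{-D}).\tag{5.5}$$

### 5.3 Integrating out the Gaussian component

Write $H^{1-\tau}=H_0+V$, where $H_0=\sqrt{1-\tau}H$ and $V=\sqrt\tau H^{\rm G}$. Now build $Q$ from this $H_0$, and put
$$R_\sigma=(H_0-z_\sigma-\tau m_\sigma)^{-1},\qquad\text{so that }\|R_\sigma\|_\circ\le C.$$
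If $\tau=1$, then $R_\sigma=m_\sigma$. Otherwise
$$R_\sigma=(1-\tau)^{-1/2}(H-\tilde z_\sigma)^{-1},\qquad m(\tilde z_\sigma)=\sqrt{1-\tau}\,m_\sigma,$$
and the $\tilde z_\sigma$ form a $\tau$-family.

In this subsection let $T_{xy}=R_{xy}R'_{yx}$ and $\Theta=\xi(1-(1-\tau)\xi S)^{-1}$. Fix $H_0$ in the overwhelming event on which (5.1) holds and
$$\max_{x,y}|R_{xy}-m\delta_{xy}|+\tau\|S(T-\Theta)S\|\le\mathsf M^{-\delta/3}\tag{5.6}$$
for all pairs of parameters. Until the last paragraph of this section, expectations are conditional on $H_0$.

Call an array *approximable* if, for every $D$, it agrees on this event with a polynomial array in the $R_\sigma$ up to $O(\mathsf M^{-D})$. Approximability is preserved by sums, products and index summations. When it holds uniformly in a parameter, it is also preserved by integration over that parameter. We show that expectations of products of resolvent entries of $H_0+V$ are approximable.

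**An a priori bound.** We claim that, with overwhelming probability,
$$\|(H_0+V-z)^{-1}\|_\circ\le C\mathsf M^{3\alpha}\quad\text{if }|z-E_\sigma|\le C\tau,\ |\operatorname{Im}z|\ge c\eta.\tag{5.7}$$
Let $\zeta=\tau\mathsf M^\alpha$. If $\zeta\ge1$, the claim follows from $Q\ge1$.

Otherwise, $Q_\zeta VQ_\zeta$ has $\varsigma^2\lesssim\tau/\zeta=\mathsf M^{-\alpha}$. By (T1) its norm is at most $\mathsf M^{-\alpha/4}$ with overwhelming probability. A Neumann series then gives $\|Q_\zeta^{-1}G_\zeta Q_\zeta^{-1}\|\le C$ for $G_\zeta=(H_0+V-E_\sigma-i\zeta)^{-1}$. With $w=z-E_\sigma-i\zeta$ we have
$$G=G_\zeta+wG_\zeta^2+w^2G_\zeta GG_\zeta.$$
Since $\|Q_\zeta\|^2\le C/\zeta$ and $\|Q^{-1}Q_\zeta\|\le C$, we get $\|G\|_\circ\le C\zeta/\eta$. This is (5.7). The proof also applies if the variance of $V$ is reduced.

**The stability operator.** Put $\mathcal S[Z]=\sum_{x,y}S_{xy}Z_{yy}e_{xx}$. Then
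$$\tau\|\mathcal S[Z]\|_*\le C\max_x|Z_{xx}|\lesssim\|Z\|_\circ.\tag{5.8}$$
For $\theta\in[0,1]$ let $\mathcal LZ=Z-\tau\theta R\,\mathcal S[Z]R'$. We claim that
$$\|\mathcal L^{-1}\|_{\circ\to\circ}\lesssim\mathsf M^{2\alpha},\quad\text{and }\mathcal L^{-1}\text{ is approximable, uniformly in }\theta.\tag{5.9}$$

On the diagonal of $Z$, the operator $\mathcal L$ acts as $1-\tau\theta TS$. Once the diagonal is known, $Z=\mathcal LZ+\tau\theta R\mathcal S[Z]R'$. By (5.8) it suffices to treat $(1-\tau\theta TS)^{-1}$ on $\ell^\infty$.

By Cauchy–Schwarz, the Ward identity and (5.6), the row and column sums of $\tau|T_{xy}|$ are at most
$$\max_{\sigma,x}\frac{\tau|\operatorname{Im}(R_\sigma)_{xx}|}{\tau|\operatorname{Im}m_\sigma|+|\operatorname{Im}z_\sigma|}\le1-cM^{-2\alpha}.$$
This gives the norm bound.

Next let $\mathring T=T-\Theta$ and
$$U=(1-\tau\theta\Theta S)^{-1}=1+\tau\theta\xi S\big(1-(1-\tau+\tau\theta)\xi S\big)^{-1}.$$
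This is the identity plus a lifted kernel, and $\|U\|\le C\tau/\eta$. We have
$$(1-\tau\theta TS)^{-1}=\sum_{a\ge0}(\tau\theta U\mathring TS)^aU.$$
Since $U$ commutes with $S$, we have $(U\mathring TS)^2=U\mathring TU(S\mathring TS)$. Together with $\tau\|\mathring T\|\le C$ and (5.6), this gives
$$\|(\tau U\mathring TS)^2\|\le C\mathsf M^{4\alpha-\delta/3}.$$
So a bounded number of terms gives accuracy $\mathsf M^{-D}$. This proves (5.9).

**A closed system.** Let $V_0,\dots,V_k$ be jointly Gaussian copies of $V$, with correlation coefficients $\theta_{ab}\in[0,1]$. Let $G_a=(H_0+V_a-z_a)^{-1}$, where each $z_a$ belongs to the family. For deterministic matrices $B_a$ write
$$C_{ab}=G_aB_{a+1}G_{a+1}\cdots B_bG_b.$$
Define
$$\Phi_0=\mathbb EG_0-R_0,\qquad\Phi_k(B_1,\dots,B_k)=\mathbb EC_{0k}\quad(k\ge1).$$
The norm $\|\Phi_k\|$ is the multilinear norm from $\|\cdot\|_*$ to $\|\cdot\|_\circ$, maximized over the spectral parameters and correlations. Put $\Lambda=\mathsf M^{6\alpha}$. By (5.7), $\|\Phi_k\|\lesssim\Lambda^{(k+1)/2}$ for all $k$.

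Insert $G_0=R_0-R_0(V_0+\tau m_0)G_0$ and integrate by parts. This gives
$$\mathbb EC_{0k}=R_0B_1\mathbb EC_{1k}-\tau m_0R_0\mathbb EC_{0k}+\tau R_0\sum_{j=0}^k\theta_{0j}\,\mathbb E\big[(\mathcal S[C_{0j}]+\mathbf 1_{\beta=1}S\circ C_{0j}^{\mathsf T})C_{jk}\big].\tag{5.10}$$
For $k=0$ the first term is $R_0$.

The transposed term is $\sum_{x,y}S_{xy}e_{xx}\mathbb E[C_{0j}^{\mathsf T}e_{yy}C_{jk}]$. It is linear in $\Phi_{k+1}$, because $G_a$ and $Q$ are symmetric when $\beta=1$.

For the other term we use the Gaussian covariance formula:
$$\mathbb E[\mathcal S[C_{0j}]C_{jk}]-\mathcal S[\mathbb EC_{0j}]\mathbb EC_{jk}=\tau\int_0^1\!d\vartheta\sum_{a\le j\le b}\theta_{ab}\sum_{x,y,u,v}S_{xy}S_{uv}\,e_{xx}\mathbb E\big[C'_{jb}e_{uu}(Z+\mathbf 1_{\beta=1}Z^{\mathsf T})e_{vv}C'_{bk}\big].$$
Here $Z=C_{aj}e_{yy}C_{0a}$, and the primed factors use a copy of $(V_0,\dots,V_k)$ having correlation $\vartheta$ with the original. Each word on the right contains $k+4$ resolvents, so the right side is linear in $\Phi_{k+3}$.

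In both of these terms, every sum against $S$ comes with a factor $\tau$. By (5.2), each such sum gains $\mathsf M^{-\delta/6}$. The terms containing $\tau\mathcal S[R_0-m_0]$ gain $\mathsf M^{-\delta/3}$, by (5.6) and (5.8).

Now substitute $\mathbb EG_a=R_a+\Phi_0$ in (5.10). Move $\tau\theta_{0k}R_0\mathcal S[\Phi_k]R_k$ to the left side and apply $\mathcal L^{-1}$. The result has the form
$$\Phi_k=\mathsf f_k+\mathsf l_k(\Phi_{k-1})+\sum_{j=0}^k\mathsf b_{jk}(\Phi_j,\Phi_{k-j})+\mathsf r_k(\Phi_k,\Phi_{k+1},\Phi_{k+3}).\tag{5.11}$$
The constant terms are $\mathsf f_0=\mathcal L^{-1}(\tau R_0\mathcal S[R_0-m_0]R_0)$ and $\mathsf f_1=\mathcal L^{-1}(R_0B_1R_1)$, with $\mathsf f_k=0$ for $k\ge2$. The maps $\mathsf l_k$ and $\mathsf r_k$ are linear, $\mathsf l_0=0$, and $\mathsf b_{jk}$ is bilinear. They satisfy
$$\|\mathsf l_k\|+\|\mathsf b_{jk}\|\lesssim\Lambda,\qquad\|\mathsf f_0\|+\|\mathsf r_k\|\lesssim\mathsf M^{2\alpha-\delta/6}\le\Lambda^{-20}.$$
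By (5.9), the $\mathsf f_k$ are approximable and all these maps preserve approximability. The matrix $Q$ enters only through the norms.

For $k=0$, equation (5.11) gives
$$\|\Phi_0\|\lesssim\Lambda^{-15}+\Lambda\|\Phi_0\|^2.$$
The same inequality holds for $G=(R^{-1}+\sqrt{\tau'}H^{\rm G}+\tau'm)^{-1}$, for every $0\le\tau'\le\tau$. At $\tau'=0$ we have $\Phi_0=0$. Continuity in $\tau'$ therefore yields $\|\Phi_0\|\lesssim\Lambda^{-15}$. In particular,
$$\|\Phi_k\|\lesssim\Lambda^{2k-1}\qquad\text{for all }k\ge0.$$

**Iteration.** Set $\Phi_k^{[0]}=0$. For $p\ge1$ define $\Phi_k^{[p]}$ by the right side of (5.11), using $\Phi_j^{[p]}$ for $j<k$ and $\Phi_j^{[p-1]}$ for $j\ge k$. Each iterate is approximable. We claim that
$$\|\Phi_k-\Phi_k^{[p]}\|\lesssim\Lambda^{2k-1-p}.\tag{5.12}$$

We induct on $p$ and then on $k$. The induction hypothesis implies that all earlier iterates of $\Phi_j$ are $\lesssim\Lambda^{2j-1}$, and that those of $\Phi_0$ are $\lesssim\Lambda^{-2}$. The contributions to the error are as follows.

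- The term $\mathsf l_k$ gives $\Lambda\cdot\Lambda^{2k-3-p}$.
- A bilinear term with the error in a factor of index $j<k$ gives $\Lambda\cdot\Lambda^{2j-1-p}\Lambda^{2(k-j)-1}$.
- If the error is in a factor of index $k$, the other factor has index $0$. This gives $\Lambda\cdot\Lambda^{-2}\Lambda^{2k-p}$.
- The term $\mathsf r_k$ gives $\Lambda^{-20}\Lambda^{2k+6-p}$.

Each is at most $\Lambda^{2k-1-p}$, which proves (5.12). Taking $p$ large shows that every $\Phi_k$ is approximable.

Finally, choose all $\theta_{ab}=1$ and let the $B_a$ be matrix units. We conclude that the conditional expectation of $\tilde O(H_0+V)$ is approximable. With (5.5), this gives
$$\mathbb EO(H)=\mathbb EO'+O(\mathsf M^{-D})$$
for an observable $O'$ in the $R_\sigma$. If $\tau=1$, then $O'$ is a deterministic Laurent polynomial in $1/n$. Otherwise $\mathbf P(\tau)$ applies to it. This proves Proposition 8. ∎

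## 6. Proofs of Theorems 1 and 3

Set $n=1$. The local law in Theorem 3 follows from Proposition 8 and Lemma 7. The eigenvector bound follows from $|u_x|^2\le2\eta\operatorname{Im}G_{xx}(E+i\eta)$, which holds when the eigenvalue is within $\eta$ of $E$, and a union bound over a grid of energies.

For an $\eta$-family, Lemma 6, Proposition 4 and Lemma 5 give
$$|\mathbb E\operatorname{Tr}G(z)-Nm|\lesssim N/M,$$
$$\big|\operatorname{Cov}(\operatorname{Tr}G(z_1),\operatorname{Tr}G(z_2))-\mathcal C(z_1,z_2)\big|\lesssim g(s)\mathcal R(s),\qquad s=|\operatorname{Re}(z_1-z_2)|+\eta.\tag{6.1}$$
The covariance here is bilinear. In the first estimate the family has one member, so the parameter $s$ of Proposition 4 is of order one. Likewise, cumulants of order $r\ge3$ are
$$\lesssim g(\eta)\eta^{2-r}\mathcal R(\eta)\le g(\eta)\mathcal R(\eta)^{r/2}.$$

The function $\log(1+mx+m^2)$ has $a_\ell=-(-m)^\ell/\ell$. Hence
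$$\mathcal C(z_1,z_2)=\mathcal V\big((\cdot-z_1)^{-1},(\cdot-z_2)^{-1}\big).$$
This proves Theorem 1 for the Cauchy kernel.

Now let $\phi_i$ be Schwartz and let $\varepsilon'>0$ be small. Cut $f_i$ off smoothly to $|x-E_i|\le\eta W^{\varepsilon'}$, and call the result $f$. Put $\tilde f(x+iy)=\sum_{a\le p}f^{(a)}(x)(iy)^a/a!$. Then $|\bar\partial\tilde f|\le|f^{(p+1)}(x)||y|^p$.

For large $p$, the Cauchy–Pompeiu formula on the strip $|y|\le\eta W^{-\varepsilon'}$ gives
$$f_i(x)=\int\frac{\mu_i(dz)}{x-z}+h_i(x),\qquad\sup_t(1+|t|)^3|\hat h_i(t)|=O(W^{-D}).\tag{6.2}$$
Here $\mu_i=\pm\tilde f(z)\,dx/(2\pi i)$ on the lines $y=\pm\eta W^{-\varepsilon'}$, and its total variation is $O(1)$.

The function $h_i$ is negligible in $X_i$. It is also negligible in $\mathcal V$, because $|\mathcal V(f,h)|\le CN\|f\|_{C^1}\|h\|_{C^1}$. Integrating the resolvent estimates against the $\mu_i$ loses at most $W^{C\varepsilon'}$. This proves Theorem 1. ∎

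**Remark.** If $A$ is bounded and $\eta\ge W^{-C}$, then (1.2) holds with no upper bound on $L$. Indeed, the spectrum then lies in $|x|\le C\sqrt M$. On this interval, approximate $f_i$ in $C^1$ within $W^{-D}$ by a polynomial of degree $W^{C_D}$.

Interlacing and the Efron–Stein inequality give $\operatorname{Var}\operatorname{Tr}h(H)\le CN\|h\|_{BV}^2$. So the approximation changes the covariance and $\mathcal V$ by $O(NW^{C-D})$. For polynomials, both quantities divided by $N$ are independent of $L$ once $L$ exceeds a fixed power of $W$.

## 7. Proof of Corollary 2

By Theorem 1 and (6.2), it suffices to evaluate $\iint\mathcal C(z,w)\mu_1(dz)\mu_2(dw)$. We have $\sum_q\hat S(q)=\operatorname{Tr}S=0$ and $\sum_q\hat S(q)^2=O(N/M)$. So $\mathcal C=O(N/M)$ when $z$ and $w$ lie in the same half-plane.

Let $\operatorname{Im}z>0>\operatorname{Im}w$, and put $v(z)=\sqrt{4-z^2}$. Then $\xi=e^{-\zeta}$ with $\zeta=-i\int_w^zdu/v(u)$, and
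$$\mathcal C(z,w)=\frac2{\beta v(z)v(w)}\sum_q\frac{\xi\hat S(q)}{(1-\xi\hat S(q))^2}+O(N/M).$$
Put $\chi_0(q)=\chi(q/\sqrt{\lambda_0})$ and $\psi=-\log\hat S$. By (2.1) and the two sums above, the part weighted by $1-\chi_0$ is $O(N/M)$. Since $e^{-u}(1-e^{-u})^{-2}=u^{-2}+O(1)$, we obtain
$$\mathcal C(z,w)=\frac2{\beta v(z)v(w)}\sum_q\frac{\chi_0(q)}{(\zeta+\psi(q))^2}+O(N/M).\tag{7.1}$$
Here $|\zeta+\psi(q)|\asymp|z-w|+|q|^2$, and
$$\psi(q)=q\cdot\mathsf Dq+\frac12(q\cdot\mathsf Dq)^2-\frac1{24}\sum_xS_{0x}(q\cdot x/W)^4+O(|q|^6).\tag{7.2}$$

For $d\le3$, keep only the leading terms of $\zeta$ and $\psi$. The relative error in each summand is $O(W^{\varepsilon'}s+|q|^2)$. Summing gives
$$\mathcal C(z,w)=\frac2\beta\sum_{q\in\frac{2\pi W}L\mathbb Z^d}\big(v\,q\cdot\mathsf Dq-i(z-w)\big)^{-2}+O\big(W^{C\varepsilon'}\sqrt s\,\mathcal R(s)\big).$$
The sum equals $\int_0^\infty t\,\Pi(t)e^{it(z-w)}dt$. So the main term is the bilinear form in (i), evaluated on $(x-z)^{-1}$ and $(x-w)^{-1}$. That form vanishes for two parameters in the same half-plane. Integrating against $\mu_1\otimes\mu_2$ proves (i).

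Poisson summation gives
$$\Pi(t)=\mathsf n(4\pi vt)^{-d/2}\big(1+O(e^{-c/(t\eta_c)})\big)\qquad\text{for }t\eta_c\le1.$$
Together with (i) and the decay of $\hat\phi_i$, this proves (ii).

In (iii) we have $|\zeta|\ge W^c\eta_c$, and the summand in (7.1) is smooth on the scale $|\zeta|^{1/2}$. Poisson summation therefore replaces the sum by an integral, with negligible error. By (7.2) and polar coordinates in $\mathsf D^{1/2}q$, the sum equals $\mathsf n(4\pi)^{-d/2}$ times
$$\begin{cases}\Gamma(2-d/2)\,\zeta^{d/2-2}\big(1+O(|\zeta|^{1/2})\big),&d=1,3,\\\zeta^{-1}+(\mathsf q-1)\big|\log|\zeta|\big|+O(1),&d=2,\\\big|\log|\zeta|\big|+O(1),&d=4.\end{cases}$$
For $d=2$ we used that $\cos^4$ has mean $3/8$.

Up to negligible errors, the two halves of $\mu_i$ have masses $\pm1/(2\pi i)$. The two choices of opposite half-planes give complex conjugate contributions. For $d=1,3$ we have $\zeta=\pm i(\omega/v)(1+o(1))$ on the supports, which gives (iii). For $d=4$ we have $\log|\zeta|=\log s+O(\varepsilon'\log W)$ with $\varepsilon'$ arbitrarily small, which also gives (iii).

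For $d=2$, the function $(v(z)v(w)\zeta)^{-1}$ extends holomorphically across the real axis near the two disjoint supports. By Stokes' theorem both lines can be moved to the real axis with negligible error. There the function is purely imaginary, so it cancels against its conjugate. The logarithmic term remains. ∎
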